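\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\hh}{\mathfrak h}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}
\newcommand{\VV}{\mathcal V}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\s}{{\rm S}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}

\title{Approach to equilibrium for open quantum chains\\ at all temperatures and coupling strengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a quantum chain with free Fermi reservoirs attached to each site thermalizes under the exact Hamiltonian dynamics. The chain, finite or infinite, consists of spins or fermions with an arbitrary bounded interaction of finite range. For every positive temperature, every coupling constant $\lambda\neq0$ and every initial state of the chain, local averages converge exponentially to their values in the coupled equilibrium state. The rate is independent of the length of the chain, and it is at least of order $\lambda^2$ for small $\lambda$. We make no Markov approximation. The proof is based on a spectral deformation of the Liouvillean which leaves the interacting equilibrium vector fixed. As applications we obtain return to equilibrium for the infinite system, and the preparation of one-dimensional Gibbs states in polynomial time by continuously coupled reservoirs.
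\end{abstract}

\section{Introduction and outline of main results}

We consider an interacting quantum chain $\s$, each site of which is in contact with a heat reservoir. Our aim is to show that the Hamiltonian dynamics drives $\s$ to equilibrium, at a rate which does not deteriorate when the chain grows and the coupling constant $\lambda$ stays fixed.

For a fixed finite-dimensional system and small $\lambda$, convergence to a stationary state has been proved by spectral deformation \cite{JP1,BFS,JP2}, by positive commutators \cite{Me,FM} and by polymer expansions \cite{DK}. The admissible size of $\lambda$ depends on the system, in particular on the spacing of its Bohr frequencies. These results therefore do not survive the thermodynamic limit of $\s$.

For long chains much is known once the reservoirs are replaced by a Markovian Gibbs sampler. A spectral gap independent of the length $n$ is proved at all temperatures in \cite{BC}, and rapid mixing in \cite{CD,Ki,RS}. The closest results for Hamiltonian baths rest on a comparison with such samplers. In \cite{Sl}, lattice systems at high temperature (or with weak interactions) are shown to come $\epsilon$-close to their Gibbs state in time $\widetilde O(n^7\epsilon^{-2})$, for a coupling of size $\widetilde O(\epsilon n^{-3})$. It is remarked there that for local observables the coupling need not shrink with $n$; the comparison still leaves an error which does not decay in time. In \cite{DLZ}, chains are treated at all temperatures, with bath qubits that are reset repeatedly and with $\lambda^2\sim\epsilon/n$. The case of a chain at arbitrary temperature with a continuously coupled reservoir is stated as open in both papers. We solve this problem for fermionic reservoirs, without any smallness condition on $\lambda$, and for infinite chains as well.

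Each site $x\in\mathbb Z$ carries $\nu$ Majorana operators $\gamma_j=\gamma_j^*$, where $j=(x,i)$, $1\le i\le\nu$, and $\{\gamma_j,\gamma_{j'}\}=\delta_{jj'}$. To each $j$ we attach a free Fermi gas at inverse temperature $\beta\in(0,\infty)$, written in the energy representation. The formal Hamiltonian of an interval $\Lambda$ is
\begin{equation}\label{ham}
\sum_{\{x,x+1\}\subset\Lambda}H_x+\sum_j\int_0^\infty u\,a_j^*(u)a_j(u)\,du+i\lambda\sum_j\gamma_j\big[a_j^*(g)+a_j(g)\big].
\end{equation}
Here $H_x$ is an even self-adjoint polynomial in the $\gamma_j$ of the sites $x,x+1$, with $\|H_x\|\le H_{\max}$. Translation invariance is not required. Every bounded even interaction of finite range takes this form after grouping sites. Spin chains are a special case, see Section \ref{appl}.

We extend the form factor to the line by $g(-u)=\overline{g(u)}$ and make two assumptions.
\begin{itemize}
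\item[{\bf (A)}] {\it Analyticity.} The function $g$ is analytic in a strip $|\Im u|<r_0$, where it satisfies $|g(u)|\le Ce^{-\beta|\Re u|}$.
\item[{\bf (E)}] {\it Effective coupling.} We have $g(u)\ne0$ for all real $u$.
\end{itemize}
The Gaussian $g(u)=e^{-u^2}$ satisfies both, for every $\beta$. Neither assumption involves the $H_x$.

\subsection{Dynamics of $\s$}

Let $\tau_\Lambda^t$ be the dynamics generated by \eqref{ham} and let $\omega_\Lambda$ be its equilibrium (KMS) state. Let $\omega_\rho$ be the product of an arbitrary state $\rho$ of $\s$ with the equilibrium state of the free reservoirs. Our main result, Theorem \ref{main}, says that for every observable $Y$ of $\s$ supported in an interval $I\subset\Lambda$, and all $t\ge0$,
\begin{equation}\label{result}
\big|\omega_\rho(\tau^t_\Lambda(Y))-\omega_\Lambda(Y)\big|\le\|Y\|\exp\Big(C|I|+C\min\{|\Lambda|,t\}^{4/5}-c\lambda^2t\Big).
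\end{equation}
The constants $C,c>0$ do not depend on $\Lambda$, which may be $\mathbb Z$, nor on $\rho$. They are uniform in $0<|\lambda|\le\lambda_{\max}$, where $\lambda_{\max}$ is arbitrary.

\medskip
{\it Discussion of \eqref{result}.} -- For fixed $\lambda$, the right side is at most $C_\lambda e^{C|I|}e^{-c\lambda^2t/2}\|Y\|$. A local observable thus thermalizes in a time independent of the length of the chain. The order $\lambda^2$ is the one predicted by the golden rule. We have not optimized the exponent $4/5$, nor the dependence of the constants on $\beta$.

-- As in \cite{JP2,MS}, we use the trace state of $\s$ as reference state, and a non-self-adjoint generator $K$ annihilating the reference vector. Its interaction term has size $\lambda|\Lambda|$, so its resonances cannot be located by perturbation theory. The new element is a generator of spectral deformation which is quadratic in {\it dressed} annihilation operators, namely those which annihilate the coupled equilibrium vector. All error terms are then bounded by the dressed number operator, with no factor $|\Lambda|$.

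-- This generator contains a term mixing system and field, in the spirit of \cite{Me,FM} and of hypocoercivity \cite{Vi}. Deformation along a general conjugate operator is studied in \cite{EMR}. Our equilibrium estimates adapt Araki's one-dimensional methods \cite{Ar} and the Poincar\'e inequality of \cite{BC} to sites of infinite dimension. To reach arbitrary initial states we use that a very large density dissipates fast. This idea comes from \cite{GMT} and, for quantum Markov semigroups, from \cite{CD}. We combine it with the finite speed of propagation, as is done in \cite{HS} for stochastic Ising chains.

\subsection{Applications}\label{appl}

{\bf Spin-fermion chains.} Take a spin-$\frac12$ chain with any bounded interaction of finite range. Give each spin its own three-component Fermi gas, the gases of different spins being independent tensor factors, and let the coupling be
\begin{equation}\label{spin}
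\lambda\sum_x\sum_{i=1}^3\sigma_x^i\otimes\tfrac1{\sqrt2}\big[a^*_{x,i}(g)+a_{x,i}(g)\big].
\end{equation}
Then \eqref{result} holds, as do the two statements below. This covers Heisenberg chains, with or without disorder. The Hubbard chain is the case $\nu=4$ of \eqref{ham}.

\medskip
{\bf Return to equilibrium.} For $\Lambda=\mathbb Z$, the Liouvillean of the coupled system has the simple eigenvalue zero, and the rest of its spectrum is absolutely continuous. Every state normal with respect to $\omega_{\mathbb Z}$ converges to $\omega_{\mathbb Z}$ on the whole algebra, reservoirs included.

\medskip
{\bf Preparation of Gibbs states.} Let $n=|\Lambda|<\infty$ and $0<\epsilon<1$. From any initial state, $\s$ is within trace distance $\epsilon$ of the restriction of $\omega_\Lambda$ as soon as
\begin{equation}\label{tmix}
t\ge C\lambda^{-2}\big(n+\log(1/\epsilon)\big).
\end{equation}
If $\lambda^2=c\epsilon/n$, the same holds for the Gibbs state of $\sum_xH_x$. The time needed is then $\widetilde O(n^2/\epsilon)$, at every temperature.

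\section{Spectral deformation uniformly in the volume}

We define the model precisely in Section \ref{model}. In Section \ref{proof} we state and prove Theorem \ref{main}, which contains \eqref{result}. Constants $C,c>0$ may change from line to line. They depend only on $\beta,\nu,g,H_{\max},\lambda_{\max}$ and on their subscripts. Scalar products are antilinear in the first argument.

\subsection{Description of the model}\label{model}

For $\Gamma\subset\mathbb Z$ let $\hh_\Gamma$ be the direct sum of copies of $\mathbb C\oplus L^2(\mathbb R,du)$, one for each $j$ with site in $\Gamma$. We write $e_j$ for the unit vector of the $j$-th copy of $\mathbb C$, and $f_j$ for $f\in L^2(\mathbb R)$ placed in the $j$-th copy of $L^2$. The operator $h$ vanishes on the $e_j$ and multiplies by $u$ on $L^2$. The conjugation $\sharp$ fixes the $e_j$, and $f^\sharp(u)=\overline{f(-u)}$.

The $C^*$-algebra $\mathfrak A_\Gamma$ is generated by operators $B(f)$, linear in $f\in\hh_\Gamma$, with
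$$B(f)^*=B(f^\sharp),\qquad\{B(f)^*,B(f')\}=\ip f{f'}.$$
We set $\gamma_j=B(e_j)$, and $a_j^*(f)=B(f_j)$ if $f$ is supported in $u>0$. The $\gamma_j$ generate the algebra $\mathfrak S_\Gamma$ of the chain. The free dynamics is $B(f)\mapsto B(e^{ith}f)$. Its KMS state $\omega_0$ is quasi-free, with
$$\omega_0\big(B(f)^*B(f')\big)=\ip f{w_+^2f'},\qquad w_\pm=(1+e^{\mp\beta h})^{-1/2},$$
and it is the normalized trace on $\mathfrak S_\Gamma$. For finite $\Lambda$ we have $\omega_\rho(X)=\omega_0(\varrho X)$ on $\mathfrak A_\Lambda$, where $\varrho\in\mathfrak S_\Lambda$ is the density of $\rho$ with respect to this trace.

For a finite interval $\Lambda$, the dynamics $\tau_\Lambda$ and its KMS state $\omega_\Lambda$ are obtained from the free ones by the bounded perturbation \cite[Section 5.4]{BR}
$$V=H+i\lambda\sum_j\gamma_jB(g_j),\qquad H=\sum_{\{x,x+1\}\subset\Lambda}H_x.$$
We use the Lieb--Robinson bound in the following form. If $Y\in\mathfrak A_I$, and the interval $\Lambda'\subset\Lambda$ contains all sites of $\Lambda$ within distance $\ell$ of the interval $I\subset\Lambda$, then
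\begin{equation}\label{LR}
\|\tau_\Lambda^t(Y)-\tau_{\Lambda'}^t(Y)\|\le C\|Y\|e^{v|t|-\ell},
\end{equation}
where $v$ depends only on $H_{\max}$. The usual iteration \cite{NSY} involves only the even bond terms $H_x$, so the reservoirs do not affect it. Hence $\tau_{\mathbb Z}=\lim\tau_\Lambda$ exists. We let $\omega_{\mathbb Z}$ be any weak$^*$ limit point of $\omega_{[-n,n]}$. It is a KMS state \cite[Proposition 5.3.25]{BR}.

For finite $\Lambda$ we write $\hh=\hh_\Lambda$ and work in the GNS representation of $\omega_0$, on the antisymmetric Fock space $\FF$ over $\hh$ (see Appendix \ref{AW}). Its vacuum is $\Omega_0$, its annihilation operators are $b(f)$, and $c_j=b(e_j)$. Let $L_0=\dG(h)$ and let $J$ be the modular conjugation. The modular operator is $\Delta=e^{-\beta L_0}$. By \cite{DJP}, $\tau_\Lambda$ is implemented by the Liouvillean
$$L=L_0+V-JVJ,$$
and $\omega_\Lambda$ is given by the unit vector $\Omega$ proportional to $e^{-\beta(L_0+V)/2}\Omega_0$.

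We denote by $\FF_\Gamma\subset\FF$ the space of vectors with no particle outside $\Gamma$, and by $\BB_\Gamma$ the von Neumann algebra generated by the $b(f)$, $f\in\hh_\Gamma$. Even elements of $\BB_\Gamma$ commute with $\BB_{\Lambda\setminus\Gamma}$. Finally, $b\psi=\sum_if^{(i)}\otimes b(f^{(i)})\psi\in\hh\otimes\FF$, where $(f^{(i)})$ is an orthonormal basis of $\hh$.

\subsection{Proof of \eqref{result}}\label{proof}

\begin{theorem}[Approach to equilibrium]\label{main}
Assume (A) and (E), and let $\beta,\nu,H_{\max},\lambda_{\max}$ be arbitrary. There are $C,c>0$ such that the following holds whenever $0<|\lambda|\le\lambda_{\max}$ and $\Lambda$ is a finite interval or $\mathbb Z$.
\begin{itemize}
\item[(a)] The bound \eqref{result} holds for all states $\rho$, all finite intervals $\emptyset\ne I\subset\Lambda$, all $Y\in\mathfrak S_I$ and all $t\ge0$.
\item[(b)] If $X,Y\in\mathfrak A_\Lambda$ are polynomials in the $\gamma_j$ and in fields $B(f_j)$ with Hermite functions $f$, then
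$$\big|\omega_\Lambda(X\tau_\Lambda^t(Y))-\omega_\Lambda(X)\omega_\Lambda(Y)\big|\le C_{X,Y}\,e^{-c\lambda^2|t|}.$$
\end{itemize}
\end{theorem}

{\it Remarks.} 1. By \eqref{LR}, both bounds pass to the limit $\Lambda\uparrow\mathbb Z$. It is enough to prove them for finite $\Lambda$.

2. Part (a) shows that the restriction of $\omega_{\mathbb Z}$ to $\s$ does not depend on the choice of the limit point.

\medskip
From now on $n=|\Lambda|<\infty$. The proof takes seven steps.

\subsubsection{Local expansions}

An {\it $r$-test vector} is a vector $e_j$, or a vector $f_j$ with $f$ analytic in $|\Im u|<r$ and $|f(u)|\le\sqrt re^{-r|\Re u|}$ there. Its norm is at most one. A {\it monomial} $X$ of degree $k$ is a product of $k$ operators $b(f)$ or $b^*(f)$ with $r$-test vectors $f$. A {\it term} is an operator of one of the three types
$$\alpha X\ \text{ on }\FF,\qquad\alpha f\otimes X:\FF\to\hh\otimes\FF,\qquad\alpha\kb f{f'}\otimes X\ \text{ on }\hh\otimes\FF,$$
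with $\alpha\in\mathbb C$ and $r$-test vectors $f,f'$, together with a non-empty interval $I\subset\Lambda$ containing all the sites involved. Its {\it $\kappa$-weight} is $|\alpha|e^{\kappa(|I|+k)}$.

A {\it local sum} is a series or integral of terms of one type such that, for every $\kappa\ge0$ and every site $x$, the terms with $I\ni x$ have total $\kappa$-weight at most $C_\kappa$. Both $r$ and $C_\kappa$ must be independent of $\Lambda$ and $\lambda$. The sum is {\it localized at $x$} if all its intervals contain $x$. We shall use the following elementary facts.
\begin{itemize}
\item[(L1)] Sums on $\FF$ localized at $x$ form an algebra, in which the total weights are submultiplicative. Omitting the terms which reach distance $\ell$ from $x$ causes an error $O(e^{-\ell})$. We call this truncation.
\item[(L2)] Graded commutators of local sums are local sums. So are products in which a variable in $\hh$ is contracted. Indeed, two terms contribute only if their intervals meet. At the price of decreasing $r$, we may also apply $h$, $\partial_u$ or a bounded analytic multiplier to test vectors.
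\item[(L3)] If $f_i,f_i'\in\hh_{I_i}$ have norm at most one and the $Y_i$ are bounded on $\FF$, then by the Cauchy--Schwarz inequality $\|\sum_i\kb{f_i}{f_i'}\otimes Y_i\|\le\sup_x\sum_{i:I_i\ni x}\|Y_i\|$.
\end{itemize}
Let $\VV_r$ be the set of vectors $X\Omega_0$, where $X$ is a sum of terms with $r$-test vectors whose total weight is finite for each $\kappa$. The space $\VV=\bigcup_{r>0}\VV_r$ is dense, and it is invariant under $L_0$ and under local sums on $\FF$. By the Dyson series, $e^{itL}\VV_r=\VV_r$. Identities between unbounded operators are meant on $\VV$, where all our expansions converge absolutely.

The next lemma is a version of the complex-time locality estimate of \cite{Ar}; see also \cite{PP}.

\begin{lemma}\label{loc}
Let $\Phi(s)=\sum_i\Phi_i(s)$, $0\le s\le1$, where $\Phi_i(s)\in\BB_{I_i}$ is even, $I_i$ is an interval, and $\sum_{i:I_i\ni x}e^{\kappa|I_i|}\|\Phi_i(s)\|\le C_\kappa$ for all $s,x,\kappa$. Let $T$ be a time-ordered exponential of $\Phi$.
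\begin{itemize}
\item[(a)] For any $\Gamma\subset\Lambda$ and $X\in\BB_\Gamma$ we have $TXT^{-1}=\sum_{\Gamma'\supset\Gamma}X_{\Gamma'}$, with $X_{\Gamma'}\in\BB_{\Gamma'}$ and
$$\sum_{\Gamma'}e^{\kappa|\Gamma'|}\|X_{\Gamma'}\|\le e^{C'_\kappa|\Gamma|}\|X\|\quad\text{for every }\kappa.$$
\item[(b)] If $\Phi(s)$ is a local sum, uniformly in $s$, then conjugation by $T$ preserves local sums, and also sums localized at a given site.
\end{itemize}
\end{lemma}

\begin{proof}
Expand the solution of $X'=[\Phi,X]$ in iterated commutators. To each of them assign the union $\Gamma'$ of $\Gamma$ and of the intervals used. Every new interval must meet the previous union, so $\Gamma'$ has at most $|\Gamma|$ components. Let $a_{\Gamma'}(s)$ be the sum of the norm bounds of the contributions assigned to $\Gamma'$, up to a fixed order. Put
$$\Sigma(s)=\sum_{\Gamma'}e^{\kappa(s)|\Gamma'|}a_{\Gamma'}(s),\qquad\kappa(s)=\kappa+2C_0(1-s).$$
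In $\Sigma'$, intervals contained in $\Gamma'$ give a growth rate at most $2C_0|\Gamma'|$. This is cancelled by $\kappa'(s)|\Gamma'|$. Any other interval meeting $\Gamma'$ contains one of at most $2|\Gamma|$ endpoints of components. Hence $\Sigma'\le4|\Gamma|C_{\kappa+2C_0}\Sigma$, uniformly in the order. This proves (a).

For (b), replace the norm by the submultiplicative quantity $|\alpha|e^{\kappa k}$. A term with interval $I$ then yields terms with intervals $I'\supset I$, of total $\kappa$-weight at most $|\alpha|e^{\kappa k+C'_\kappa|I|}$. If $x\in I'$, then $|I'|\ge{\rm dist}(x,I)$. Using $\kappa+1$ in place of $\kappa$ we gain a factor $e^{-{\rm dist}(x,I)}$, which allows us to sum over $I$.
\end{proof}

\subsubsection{Passage from $L$ to $K$}

Put $V(s)=e^{-sL_0}Ve^{sL_0}$, which is $V$ with $g$ replaced by $e^{-su}g$. Let $E(s)$ solve $E'=-EV(s)$, $E(0)=1$, and put $S(s)=E(s)JE(s)J$. Then
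$$S'(s)=-S(s)\Phi(s),\qquad\Phi(s)=V(s)+JV(s)J.$$
By (A) and Appendix \ref{AW}, $\Phi(s)$ is an even local sum for $0\le s\le\beta/4$. Set $E=E(\beta/4)$, and let $S=S_\Lambda$ be the positive multiple of $S(\beta/4)$ with $\|S\Omega_0\|=1$. Define $S_I$ in the same way for subintervals $I$, and put $\Omega_I=S_I\Omega_0$.

Let $\iota(X)=\Delta^{1/4}X\Omega_0$ for $X\in\mathfrak A_\Lambda$, so that $\|\iota(X)\|\le\|X\|$. Finally, let
$$g^\pm=\cosh(\beta u/2)^{\mp1/2}g,\qquad g^0=\sinh(\beta u/2)\,g^+.$$

\begin{proposition}\label{LK}
(a) We have $S\Omega_0=\Omega$, and $K=S^{-1}LS$ is given by
\begin{equation}\label{K}
K=L_0+H-JHJ+i\lambda\sum_j\big[c_j^*b(g_j^-)-b^*(g_j^+)c_j+c_jb(g_j^0)\big].
\end{equation}
Moreover $K\Omega_0=0=L\Omega$ and $e^{itK}\iota(X)=\iota(\tau_\Lambda^t(X))$.

(b) If an interval $I$ is cut into $I_1,I_2$ at the bond $(x,x+1)$, then $S_I=GS_{I_1}S_{I_2}$, where $G^{\pm1}\in\BB_I$ are even sums localized at $x$.
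\end{proposition}

\begin{proof}
(a) Let $\sigma$ denote conjugation by $e^{-\beta L_0/4}$. The Dyson series give $E^*=\sigma^{-1}(E)$ and $E(\beta/2)=E\sigma(E)$. Therefore
$$EJEJ\Omega_0=E\Delta^{1/2}E^*\Omega_0=E(\beta/2)\Omega_0=e^{-\beta(L_0+V)/2}\Omega_0.$$
The derivative of $E(s)(L_0+V(s))E(s)^{-1}$ vanishes, so $E^{-1}(L_0+V)E=L_0+\sigma(V)$. Together with the $J$-conjugate of this identity we get $K=L_0+\sigma(V)-J\sigma(V)J$ on $D(L_0)$. This is evaluated in Appendix \ref{AW}, with the result \eqref{K}. Since $JH_xJ\Omega_0=H_x\Omega_0$, we have $K\Omega_0=0$.

If $X$ is a polynomial in fields of bounded energy support, then
$$K\iota(X)=[L_0+\sigma(V),\sigma(X)]\Omega_0=\iota([L_0+V,X]).$$
Such $X$ form a core for the generator of $\tau_\Lambda$, and the last assertion follows.

(b) Put $\hat S=S_{I_1}(s)S_{I_2}(s)$. Then $G(s)=S_I(s)\hat S^{-1}$ solves $G'=-G\,\hat S(H_x+JH_xJ)\hat S^{-1}$. By Lemma \ref{loc} and (L1), $G(s)^{\pm1}$ are localized at $x$. The normalization changes $G(\beta/4)$ by a factor between $\|G(\beta/4)\|^{-1}$ and $\|G(\beta/4)^{-1}\|$.
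\end{proof}

\subsubsection{Inequalities for the equilibrium vector}

The {\it dressed annihilation operator} is $d=(1\otimes S)bS^{-1}$. Let $b_U,d_U$ be the components of $b,d$ in $\hh_U\otimes\FF$. The kernel of $d_U$ is $\KK_U=S\FF_{\Lambda\setminus U}$. We denote by $P_U$ the orthogonal projection onto it, so that $P_\Lambda=\kb\Omega\Omega$. For spin chains without reservoirs, such projections are used in \cite{BC}.

Cutting all bonds which touch a set $\Gamma$ gives $S=G_\Gamma S^{\rm out}$. Here $\|G_\Gamma^{\pm1}\|\le e^{C|\Gamma|}$, and $S^{\rm out}$ is the product of the $S_I$ over the components $I$ of $\Lambda\setminus\Gamma$. Thus $\KK_\Gamma=G_\Gamma\FF_{\Lambda\setminus\Gamma}$ and $d_\Gamma=G_\Gamma b_\Gamma G_\Gamma^{-1}$. The number operator $b_\Gamma^*b_\Gamma$ has gap one, and $S^{\rm out}$ is isometric on $\FF_\Gamma$. Hence
\begin{equation}\label{crude}
\|(1-P_\Gamma)\psi\|\le e^{C|\Gamma|}\|d_\Gamma\psi\|,\qquad\|\phi\|\le e^{C|\Gamma|}\|S\phi\|\quad(\phi\in\FF_\Gamma).
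\end{equation}

In the next two lemmas we use the Jordan--Wigner identification $\FF=\bigotimes_x\FF_{\{x\}}$. An even element of $\BB_I$, for an interval $I$, then acts only on the factors in $I$, and monomials are simple tensors. We write $\langle\cdot\rangle_I$ for the (partial) expectation in $\Omega_I$, and $\delta(\ell)=Ce^{-c\sqrt\ell}$.

\begin{lemma}\label{clust}
Let $Q$ and $Y$ act on the factors of an interval $I$ at sites $\le x_0$ and $>x_0+\ell$, respectively. Then $|\langle QY\rangle_I-\langle Q\rangle_I\langle Y\rangle_I|\le\delta(\ell)\|Q\|\|Y\|$.
\end{lemma}

\begin{proof}
We may take $I=(0,n]$, $Q=Q^*$, $\|Q\|=\|Y\|=1$ and $\ell$ large. For $x\ge x_0$ let $G_x$ be the operator cutting $I$ at $x$, and put $F_x(Q)=\langle G_x^*QG_x\rangle_{(0,x]}$. This operator acts on $(x,n]$, and $c\le F_x(1)\le C$. Let $y>x$, and let $G'$ cut $(x,n]$ at $y$. Performing the two cuts in either order gives
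$$F_y(Q)=\langle G'^*F_x(Q)G'\rangle_{(x,y]}.$$
Let $\alpha_x^\pm\in[-1,1]$ be the best constants in $\alpha_x^-F_x(1)\le F_x(Q)\le\alpha_x^+F_x(1)$. The operators $Z_1=F_x(Q-\alpha_x^-)$ and $Z_2=F_x(\alpha_x^+-Q)$ are positive.

Put $k=\lfloor\sqrt\ell/2\rfloor$ and $y=x+2k$. By truncating $G_x$ we find positive operators $Z_i'$ on $(x,x+k]$ with $\|Z_i-Z_i'\|\le Ce^{-k}$. The truncation $G''$ of $G'$ to $(x+k,n]$ acts on other sites than $Z_i'$, and $G''^*G''\ge c$. With $z_i=\langle Z_i'\rangle_{(x,y]}\ge0$ we obtain
$$\langle G'^*Z_iG'\rangle_{(x,y]}\ge cz_i-Ce^{-k},\qquad z_1+z_2\ge c(\alpha_x^+-\alpha_x^-)-Ce^{-k}.$$
Hence $\alpha_y^-\ge\alpha_x^-+cz_1-Ce^{-k}$ and $\alpha_y^+\le\alpha_x^+-cz_2+Ce^{-k}$, so that
$$\alpha_y^+-\alpha_y^-\le(1-c)(\alpha_x^+-\alpha_x^-)+Ce^{-k}.$$
After $k$ steps from $x_0$ we reach a site $x\le x_0+\ell/2$ with $\|F_x(Q)-\alpha_x^-F_x(1)\|\le\delta(\ell)$. Since $\|[G_x,Y]\|\le Ce^{-\ell/2}$,
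$$\langle QY\rangle_I=\langle F_x(Q)Y\rangle_{(x,n]}+O(\delta(\ell))=\alpha_x^-\langle Y\rangle_I+O(\delta(\ell)).$$
The case $Y=1$ shows that $\alpha_x^-=\langle Q\rangle_I+O(\delta(\ell))$.
\end{proof}

\begin{lemma}\label{fact}
Let $I_0\subset\Lambda$ be an interval of length $\ell$, with $U\setminus U'$ to its left and $U'\setminus U$ to its right. Suppose that $I_0\subset U\cap U'$, or that $I_0$ is disjoint from $U\cup U'$. Then $\|P_UP_{U'}-P_{U\cup U'}\|\le\delta(\ell)$.
\end{lemma}

\begin{proof}
Let $\ell$ be large. Cut at both ends of $I_0$, so that $S=GG'S_{I_-}S_{I_0}S_{I_+}$. In the first case put $\mathcal H_\pm=\FF_{I_\pm}$ and $\Theta(\phi_-\otimes\phi_+)=GG'(\phi_-\otimes\Omega_{I_0}\otimes\phi_+)$. In the second case let $\mathcal H_\pm$ be the factors on the two sides of the midpoint of $I_0$, and put $\Theta=GG'$. In both cases there are closed subspaces $\mathcal X_\pm\subset\mathcal Y_\pm\subset\mathcal H_\pm$ with
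$$\KK_U=\Theta(\mathcal X_-\otimes\mathcal Y_+),\qquad\KK_{U'}=\Theta(\mathcal Y_-\otimes\mathcal X_+),\qquad\KK_{U\cup U'}=\Theta(\mathcal X_-\otimes\mathcal X_+).$$

We claim that $Z=\Theta^*\Theta$ equals $Z_-\otimes Z_++O(\delta(\ell))$, with $c\le Z_\pm\le C$. Truncate $G$ and $G'$ at distance $\ell/3$. This settles the second case. In the first case, the truncated $G^*G$ and $G'^*G'$ are sums of simple tensors whose norms add up to at most $C$. Applying Lemma \ref{clust} in $I_0$ to each pair of summands proves the claim.

For an orthogonal projection $p$, the projection onto $\Theta\,{\rm Ran}\,p$ is $\Theta R_p\Theta^*$, where $R_p=p(pZp)^{-1}p$. Let $p,p',p''$ project onto the three tensor products above. Then
$$P_UP_{U'}-P_{U\cup U'}=\Theta(R_pZR_{p'}-R_{p''})\Theta^*.$$
The bracket is a Lipschitz function of $Z$ on $c\le Z\le C$. It vanishes for $Z=Z_-\otimes Z_+$, because the subspaces are nested in each tensor factor.
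\end{proof}

\begin{proposition}[Poincar\'e and Nash inequalities]\label{PN}
Let $\psi\in\VV$.

(a) For every interval $I\subset\Lambda$ we have $\|(1-P_I)\psi\|^2\le C\|d_I\psi\|^2$.

(b) Suppose that $\|P_U\psi\|\le e^{C_*|\Lambda\setminus U|}$ for all $U\subset\Lambda$. Then, with constants depending also on $C_*$,
$$\|\psi\|\le e^{Cn^{7/10}}\qquad\text{or}\qquad\|d\psi\|^2\ge c\,n^{1/5}\|\psi\|^2.$$
\end{proposition}

\begin{proof}
Translate $I$ so that it starts at $1$. Cover it by the blocks $I_i=((2i-2)\ell,(2i+1)\ell]\cap I$, $1\le i\le N$, with $N$ minimal. Consecutive blocks share $\ell$ sites. Other pairs are separated by at least $(|i-i'|-1)\ell$ sites. Put $P_i=P_{I_i}$ and $Q_i=1-P_i$.

(a) For any two orthogonal projections, \cite[Lemma 6.3]{FNW} gives
$$Q_iQ_{i'}+Q_{i'}Q_i\ge-\|P_iP_{i'}-P_i\wedge P_{i'}\|\,(Q_i+Q_{i'}).$$
Here $P_i\wedge P_{i'}=P_{I_i\cup I_{i'}}$. By Lemma \ref{fact} we can fix $\ell$ so that these norms, summed over $i'\ne i$, give at most $\frac12$. Then $(\sum Q_i)^2\ge\frac12\sum Q_i$. The kernel of $\sum Q_i$ is $\KK_I$, so $1-P_I\le2\sum Q_i$. Now apply \eqref{crude} to each block.

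(b) For bounded $n$, use the hypothesis with $U=\emptyset$. For large $n$ take $I=\Lambda$, $\ell=\lceil\sqrt n\rceil$, $k=\lfloor n^{1/5}\rfloor$ and $\delta=\delta(\ell)\le Ce^{-cn^{1/4}}$. For $\Sigma\subset\{1,\dots,N\}$ let $T_\Sigma=T_N\cdots T_1$, where $T_i=Q_i$ if $i\in\Sigma$ and $T_i=P_i$ otherwise. Then $\sum_\Sigma T_\Sigma^*T_\Sigma=1$.

By Lemma \ref{fact}, $\|[P_i,P_{i'}]\|\le2\delta$. So each contraction $X\mapsto P_{i'}XP_{i'}+Q_{i'}XQ_{i'}$ moves $Q_i$ by at most $2\delta$, and $\sum_{\Sigma\ni i}T_\Sigma^*T_\Sigma\le Q_i+2N\delta$. With (a) this gives
\begin{equation}\label{markov}
\sum_\Sigma|\Sigma|\,\|T_\Sigma\psi\|^2\le C\|d\psi\|^2+2N^2\delta\|\psi\|^2.
\end{equation}
Next commute the $P_i$ in $T_\Sigma$ to the right, and merge them one at a time by Lemma \ref{fact}. The set $U=\bigcup_{i\notin\Sigma}I_i$ misses at most $3\ell|\Sigma|$ sites, so
\begin{equation}\label{branch}
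\|T_\Sigma\psi\|\le\|P_U\psi\|+3N^2\delta\|\psi\|\le e^{3C_*\ell|\Sigma|}+3N^2\delta\|\psi\|.
\end{equation}
Suppose the second alternative fails for a small $c$. By \eqref{markov}, the sets with $|\Sigma|\le k$ then carry at least half of $\|\psi\|^2$. There are at most $(N+1)^k$ of them, and \eqref{branch} yields
$$\|\psi\|^2\le4(N+1)^k\big(e^{6C_*\ell k}+9N^4\delta^2\|\psi\|^2\big).$$
Since $(N+1)^kN^4\delta^2\to0$ and $\ell k\le2n^{7/10}$, the first alternative holds.
\end{proof}

\subsubsection{The conjugate operator}

The commutator $[c_j,H-JHJ]$ is a polynomial in the $c_{j'},c_{j'}^*$ of three sites, and it annihilates $\Omega_0$. By normal ordering it equals $\sum_{j'}M^0_{jj'}c_{j'}$, with even polynomials $M_{jj'}^0$ on the same sites. Put $M=\sum\kb{e_j}{e_{j'}}\otimes SM^0_{jj'}S^{-1}$. This is a local sum by Lemma \ref{loc}, and $\|M\|\le C$ by (L3).

Let $p$ be the operator on $\hh$ which multiplies the $e_j$ by $-i\lambda$ and is the identity on the $L^2$ spaces. Set $D=pd$. Commuting $b$ through \eqref{K} and conjugating by $S$, we obtain
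\begin{equation}\label{DL}
DL=(L+\mathsf k)D,\qquad\mathsf k=h+\sum_j\big(\kb{g_j^+}{e_j}+\lambda^2\kb{e_j}{g_j^-}\big)+M.
\end{equation}

We look for a one-particle operator $a$ whose commutator with $\mathsf k$ is positive, using nothing about $M$ but its norm and the fact that it acts between the $e_j$. Let $\eta,\varepsilon>0$, let $m$ be a polynomial times $e^{-u^2/2}$, and put $f=\pi^{-1/2}e^{-u^2}$ and $F=\bar mf$. Define
$$a_0=i\eta\,\partial_u+i\bar m\,\partial_u\,m,\qquad\mu=i[h,a_0]=\eta+|m|^2$$
on each $L^2$ space, and $a_0=\mu=0$ on the $e_j$. Our conjugate operator is
$$A=D^*aD,\qquad a=a_0+i\varepsilon\sum_j\big(\kb{e_j}{F_j}-\kb{F_j}{e_j}\big).$$
Note that $A\Omega=0$. By \eqref{DL},
\begin{equation}\label{comm}
i[L,A]=D^*RD,\qquad R=i(\mathsf k^*a-a\mathsf k),
\end{equation}
and $R-\mu$ is a local sum.

\begin{proposition}[Positive commutator]\label{mourre}
One can choose $\varepsilon,\eta,m$, independently of $\Lambda$ and $\lambda$, such that $R\ge c$.
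\end{proposition}

\begin{proof}
Write a smooth vector $\xi\in\hh\otimes\FF$ as $(z,y)$, where $z\in\mathbb C^{\nu n}\otimes\FF$ and $y=y(u)$ takes values in the same space. Put $\mathcal N^2=\eta\|y\|^2+\|my\|^2$ and $\chi=mg^+$. We have
$$\mathsf k\xi=(z',\,uy+g^+z),\quad z'=\lambda^2\ip{g^-}y+Mz,\qquad a\xi=(i\varepsilon\ip Fy,\,a_0y-i\varepsilon Fz).$$
Also $\ip\xi{R\xi}=2\,\Im\ip{a\xi}{\mathsf k\xi}$ and $a_0g^+=i\eta(g^+)'+i\bar m\chi'$. Hence
\begin{align}
\ip\xi{R\xi}\ge{}&\mathcal N^2+2\varepsilon\,\Re\ip f\chi\|z\|^2-2\big(\sqrt\eta\|(g^+)'\|+\|\chi'\|\big)\mathcal N\|z\|\nonumber\\
&-2\varepsilon\|uf\|\,\mathcal N\|z\|-2\varepsilon\|f\|\,\mathcal N\|z'\|.\label{form}
\end{align}

Given $\varepsilon$, choose $\eta$ with $\sqrt\eta\|(g^+)'\|\le\varepsilon$. Then choose $m$ such that
\begin{equation}\label{chi}
\Re\ip f\chi>\tfrac12,\qquad\|\chi'\|<\varepsilon,\qquad\|(1-\chi)g^-\|<\sqrt\eta.
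\end{equation}
This is possible for the following reason. The conditions \eqref{chi} are open in $H^1(\mathbb R)$. They hold for $\chi_0(u/u_0)$ with $u_0$ large, if $\chi_0\in C_c^\infty$ equals one near zero. By (E), $\chi_0(u/u_0)/g^+$ lies in $H^1$. Finite combinations of Hermite functions are dense in $H^1$, and multiplication by $g^+$ is bounded there.

Writing $y=g^+my+(1-\chi)y$, we get $\|\ip{g^-}y\|\le(\|g^2\|+1)\mathcal N$. Thus $\|z'\|\le C(\mathcal N+\|z\|)$, with $C$ independent of $\varepsilon,\eta,m$. Now \eqref{form} gives
$$\ip\xi{R\xi}\ge\mathcal N^2+\varepsilon\|z\|^2-C\varepsilon\,\mathcal N(\mathcal N+\|z\|),$$
again with such a constant. For small $\varepsilon$ this is at least $\frac12(\eta\|y\|^2+\varepsilon\|z\|^2)$.
\end{proof}

We fix this choice and put $A_0=\dG(a_0)$. There are local sums $W,W',R_1$, the first two even, such that
\begin{equation}\label{AA}
A=A_0+W,\qquad S^{-1}AS=A_0+W',\qquad DA=(A+a_0+R_1)D.
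\end{equation}
Indeed, $d-b=\int_0^{\beta/4}S(s)[b,\Phi(s)]S(s)^{-1}ds$ is a local sum with odd monomials, by Lemma \ref{loc}. This and (L2) give the first formula. For the second, note that $S^{-1}A_0S-A_0$ is an integral of the local sums $[\Phi(s),A_0]$, each conjugated by a time-ordered exponential of $\Phi$. For the third, the components $D_i$ of $D$ anticommute with each other, so
$$[D_l,A]=\sum_{i,i'}\{D_l,D_i^*\}\,a_{ii'}D_{i'}.$$
By (L2), the matrix $\{D_l,D_i^*\}$ is $pp^*$ plus a local sum, and $pp^*a_0=a_0$.

\subsubsection{Analytic continuation}

Fix $r\le\pi/2\beta$ such that all local sums introduced so far are built from $r$-test vectors. We extend $\bar m$ and $\mu$ from the real axis to entire functions. They are bounded in every horizontal strip. The unitary group generated by $a_0$ is
\begin{equation}\label{flow}
(e^{-i\zeta a_0}f)(u)=\exp\Big(\int_0^\zeta(\bar mm')(h_{\zeta'}(u))\,d\zeta'\Big)f(h_\zeta(u)),\qquad\partial_\zeta h_\zeta=\mu(h_\zeta),\quad h_0=u.
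\end{equation}
By \eqref{AA}, $A$ is self-adjoint on $D(A_0)$. For small $\zeta_0$, the flow $h_\zeta(u)=u+\zeta\mu(u)+O(\zeta^2)$ is analytic in $|\zeta|<\zeta_0$, uniformly in $|\Im u|\le r$. For these $\zeta$ and $r'\in\{r,r/2\}$, formula \eqref{flow} maps $r'$-test vectors analytically to bounded multiples of $r'/2$-test vectors. It conjugates $h$ into multiplication by $h_\zeta$, and for small $\theta>0$ and real $u$,
\begin{equation}\label{damp}
\Im h_{-i\theta}(u)\le-\theta\eta/2.
\end{equation}

Thus $X^0_\zeta=e^{-i\zeta A_0}Xe^{i\zeta A_0}$ continues analytically, as a local sum, whenever $X$ is one of our local sums. We have $e^{i\zeta A}=e^{i\zeta A_0}T_0(\zeta)$, where $T_0'=iW^0_\zeta T_0$. So $X_\zeta=e^{-i\zeta A}Xe^{i\zeta A}=T_0^{-1}X^0_\zeta T_0$ is analytic as well. For a monomial $X$ of degree $k$ on an interval $I$, Lemma \ref{loc}(a) and $A\Omega=0$ give
\begin{equation}\label{mono}
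\|e^{-i\zeta A}X\Omega\|\le\|X_\zeta\|\le e^{C(|I|+k)},\qquad|\zeta|<\zeta_0.
\end{equation}
Likewise, $e^{-i\zeta A}\Psi$ is analytic and lies in $\VV$ if $\Psi\in\VV_{r/2}$.

\begin{proposition}[Dissipativity]\label{diss}
Let $\theta>0$ be a sufficiently small constant. If $\Psi\in\VV_r$, then $\psi(t)=e^{-\theta A}e^{-itL}\Psi$ satisfies
\begin{equation}\label{decay}
\frac{d}{dt}\|\psi(t)\|^2\le-c\lambda^2\|d\psi(t)\|^2,\qquad\ip\Omega{\psi(t)}=\ip\Omega\Psi.
\end{equation}
\end{proposition}

\begin{proof}
On $\VV$, the family $L_\zeta=T_0^{-1}\big(\dG(h_\zeta)+(V-JVJ)^0_\zeta\big)T_0$ is analytic. For real $\zeta$ it equals $e^{-i\zeta A}Le^{i\zeta A}$. By analytic continuation, $e^{-\theta A}L=L_{-i\theta}e^{-\theta A}$ on $\VV_r$. The curve $e^{-itL}\Psi$ is differentiable with respect to the weights of $\VV_{r/2}$. Therefore $\psi'=-iL_{-i\theta}\psi$ and
$$\frac d{dt}\|\psi\|^2=2\,\Im\ip\psi{L_{-i\theta}\psi}.$$

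Let $R(\zeta)$ and $R_1(\zeta)$ be the conjugates of $R$ and $R_1$ by $e^{-i\zeta a_0}\otimes e^{-i\zeta A}$. By \eqref{flow}, \eqref{mono} and (L3), they are analytic and bounded by $C$ in $|\zeta|<\zeta_0$. The same is then true of the solution of $\Pi'=iR_1(\zeta)\Pi$, $\Pi(0)=1$. For real $\zeta$, $e^{i\zeta A}$ preserves $\VV$, and
$$(e^{-i\zeta a_0}\otimes e^{-i\zeta A})De^{i\zeta A}\psi=\Pi(\zeta)D\psi,$$
since by \eqref{AA} both sides solve the same linear equation. With \eqref{comm} this gives
$$\partial_\zeta\ip\psi{L_\zeta\psi}=\ip{D\psi}{\Pi(\bar\zeta)^*R(\zeta)\Pi(\zeta)D\psi},$$
first for real $\zeta$ and then, by analyticity, in the disc.

The operator $\Pi(\bar\zeta)^*R(\zeta)\Pi(\zeta)$ is analytic, is bounded by $C$, and equals $R\ge c$ at the origin. By Cauchy's estimate, its real part is at least $c/2$ in a disc $|\zeta|\le\theta$ which does not depend on $\Lambda$ or $\lambda$. Integrating from $0$ to $-i\theta$, we find
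$$\Im\ip\psi{L_{-i\theta}\psi}\le-\tfrac12c\theta\|D\psi\|^2\le-\tfrac12c\theta\min\{1,\lambda^2\}\|d\psi\|^2.$$
The second formula in \eqref{decay} follows from $A\Omega=L\Omega=0$.
\end{proof}

We fix $\theta$ so that \eqref{damp} holds too. Combining \eqref{decay} with Proposition \ref{PN}(a) gives
\begin{equation}\label{gap}
\|(1-P_\Lambda)\psi(t)\|\le e^{-c\lambda^2(t-s)}\|(1-P_\Lambda)\psi(s)\|,\qquad t\ge s.
\end{equation}

\subsubsection{A bound uniform in time}

The initial state $\omega_\rho$ corresponds to the vector $\Psi=(S^*)^{-1}\varrho\,\Omega_0\in\VV_r$. Its norm can be exponentially large in $n$, so \eqref{gap} alone only gives relaxation after a time of order $n$. We now verify the hypothesis of the Nash inequality.

\begin{proposition}\label{apriori}
For this $\Psi$, all $t\ge0$ and all $\Gamma\subset\Lambda$, we have $\|P_{\Lambda\setminus\Gamma}\psi(t)\|\le e^{C|\Gamma|}$.
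\end{proposition}

\begin{proof}
Put $\Xi=S^*e^{-itL}\Psi=e^{-itK^*}\varrho\,\Omega_0$, and let $p_\Gamma$ project onto $\FF_\Gamma$. We first show that there is a constant $\kappa$ with
\begin{equation}\label{free}
\|p_\Gamma e^{-\theta A_0}\Xi\|\le e^{\kappa|\Gamma|}\quad\text{for all }\Gamma\text{ and }t\ge0.
\end{equation}
Let $(g_l,o_l)$ run through the pairs $(g_j^-,c_j)$ and $(g_j^0,c_j^*)$. For $f$ orthogonal to all $e_j$, \eqref{K} and Duhamel's formula give
$$b(f)e^{-itK^*}=e^{-itK^*}b(e^{ith}f)-\lambda\sum_l\int_0^t\ip f{e^{-ish}g_l}\,e^{-isK^*}o_l\,e^{-i(t-s)K^*}ds.$$
Such a $b(f)$ anticommutes with the $o_l$ and annihilates $\varrho\,\Omega_0$.

Let $X$ run through the ordered products of distinct operators $\sqrt2\gamma_j$ with sites in $\Gamma$. These $X$ are unitary, and the $X\Omega_0$ form an orthonormal basis of the subspace of $\FF_\Gamma$ without reservoir particles. We iterate the last formula. The component of $p_\Gamma\Xi$ with $k$ reservoir particles and with $\s$-part $X\Omega_0$ is then, up to a sign,
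\begin{equation}\label{wedge}
\lambda^k\sum_{l_1,\dots,l_k}\int_{0<s_1<\dots<s_k<t}w\ e^{-is_1h}g_{l_1}\wedge\dots\wedge e^{-is_kh}g_{l_k}\ ds.
\end{equation}
Here the $l_i$ belong to sites in $\Gamma$, and
$$\overline w=\ip{\varrho\,\Omega_0}{e^{i(t-s_k)K}o_{l_k}^*\cdots e^{i(s_2-s_1)K}o_{l_1}^*e^{is_1K}\iota(X)}.$$
By Proposition \ref{LK} and \eqref{cj}, the operators $e^{isK}$, $c_j$ and $c_j^*$ map the set $\{\iota(Y):\|Y\|\le1\}$ into itself. Since $\ip{\varrho\,\Omega_0}{\iota(Y)}=\omega_\rho(Y)$, it follows that $|w|\le1$.

By \eqref{damp}, $\|e^{-\theta a_0}e^{-ish}g_l\|\le Ce^{-\theta\eta s/2}$. After applying $e^{-\theta A_0}$, the vector \eqref{wedge} therefore has norm at most $(C|\Gamma|)^k/k!$. Summing over $k$ and over the $2^{\nu|\Gamma|}$ choices of $X$ proves \eqref{free}.

Next put $T(\zeta)=e^{-i\zeta A_0}S^{-1}e^{i\zeta A}S$. By \eqref{AA} it solves $T'=i(W')^0_\zeta T$, so it is analytic and Lemma \ref{loc} applies to it. We have $T(\zeta)\Omega_0=\Omega_0$, and by continuation from real $\zeta$,
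$$\ip{\psi(t)}{S\phi}=\ip{e^{-\theta A_0}\Xi}{T(i\theta)\phi}.$$
Write $\phi\in\FF_\Gamma$ as $Z\Omega_0$, with $Z\in\BB_\Gamma$ and $\|Z\|=\|\phi\|$. Then $T\phi=TZT^{-1}\Omega_0=\sum_{\Gamma'}Z_{\Gamma'}\Omega_0$, where $Z_{\Gamma'}\Omega_0\in\FF_{\Gamma'}$. By \eqref{free}, Lemma \ref{loc}(a) and \eqref{crude},
$$|\ip{\psi(t)}{S\phi}|\le\sum_{\Gamma'}e^{\kappa|\Gamma'|}\|Z_{\Gamma'}\|\le e^{C|\Gamma|}\|\phi\|\le e^{C'|\Gamma|}\|S\phi\|.$$
The vectors $S\phi$ form the range of $P_{\Lambda\setminus\Gamma}$.
\end{proof}

\subsubsection{Completing the proof of Theorem \ref{main}}

For part (b) and $t\ge0$, take $\Psi=X^*\Omega\in\VV_r$. Then $\omega_\Lambda(X\tau_\Lambda^t(Y))=\ip{\psi(t)}{e^{\theta A}Y\Omega}$, and the bound follows from \eqref{mono} and \eqref{gap}. Negative times are obtained by complex conjugation.

For part (a), take $\Psi=(S^*)^{-1}\varrho\,\Omega_0$ and $\|Y\|=1$. Then $\ip\Omega{\psi(t)}=1$, and $\|\psi(0)\|\le e^{Cn}$ by Proposition \ref{apriori} with $\Gamma=\Lambda$. The norm $\|\psi(t)\|$ does not increase. By Propositions \ref{PN}(b), \ref{diss} and \ref{apriori}, it decays at rate at least $c\lambda^2n^{1/5}$ as long as it exceeds $e^{Cn^{7/10}}$. It is thus below this value at time $t_0=Cn^{4/5}/\lambda^2$. From then on we use \eqref{gap}, and obtain
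\begin{equation}\label{two}
\|\psi(t)-\Omega\|\le\exp(Cn^{4/5}-c\lambda^2t),\qquad t\ge t_0.
\end{equation}
Since $\iota(Y)=Y\Omega_0$, Proposition \ref{LK} gives
$$\omega_\rho(\tau_\Lambda^t(Y))=\ip{\varrho\,\Omega_0}{e^{itK}Y\Omega_0}=\ip{\psi(t)}{e^{\theta A}SYS^{-1}\Omega}.$$
The operator $Y$ is a combination of monomials of degree at most $\nu|I|$, with coefficients of total size at most $e^{C|I|}$. By \eqref{mono} and the proof of Lemma \ref{loc}(b), $\|e^{\theta A}SYS^{-1}\Omega\|\le e^{C|I|}$. Furthermore $Y(s)=E(s)YE(s)^{-1}$ satisfies $Y'(s)=-[L,Y(s)]$, so its expectation in $\Omega$ is constant. Hence $\ip\Omega{SYS^{-1}\Omega}=\omega_\Lambda(Y)$, and \eqref{two} yields
\begin{equation}\label{finite}
|\omega_\rho(\tau_\Lambda^t(Y))-\omega_\Lambda(Y)|\le\exp(C|I|+Cn^{4/5}-c\lambda^2t).
\end{equation}
For $t\le t_0$ this holds trivially, after increasing $C$.

It remains to replace $n$ by $t$. Put $t_k=2^kt$, and let $\Lambda_k$ be the set of sites of $\Lambda$ within distance $\lceil(v+1)t_k\rceil$ of $I$. Apply \eqref{finite} at time $t_k$ to $\Lambda_k$ and to $\Lambda_{k+1}$, and compare the two dynamics by \eqref{LR}. With $c\le\lambda_{\max}^{-2}$ this gives
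$$|\omega_{\Lambda_k}(Y)-\omega_{\Lambda_{k+1}}(Y)|\le\epsilon_k:=\exp(C|I|+Ct_k^{4/5}-c\lambda^2t_k).$$
In the same way, $|\omega_\rho(\tau_\Lambda^t(Y))-\omega_{\Lambda_0}(Y)|\le\epsilon_0$. Since $\Lambda_k=\Lambda$ for large $k$, the left side of \eqref{result} is at most $2\sum_k\epsilon_k$.

If $c\lambda^2t\ge2Ct^{4/5}+1$, then $\epsilon_k\le\exp(C|I|-c\lambda^22^kt/2)$, and the sum is at most $\exp(C'|I|-c\lambda^2t/2)$. Otherwise $\exp(C'|I|+C't^{4/5}-c\lambda^2t/2)\ge2$ for suitable $C'$, and this bound holds trivially. Together with \eqref{finite}, this proves \eqref{result}. \hfill$\square$

\section{Applications: details and proofs}

\subsection{Spin-fermion chains}

We use the Majorana representation of a spin (see e.g.\ \cite{ShM}). Take three Majorana operators for each spin $x$. Put $\sigma_x^1=-2i\gamma_{x,2}\gamma_{x,3}$, and define $\sigma_x^2,\sigma_x^3$ by cyclic permutation. These operators obey the Pauli relations, and they commute for different $x$. The odd element $\hat\gamma_x=-2\sqrt2\,i\gamma_{x,1}\gamma_{x,2}\gamma_{x,3}$ is a self-adjoint unitary commuting with all spins, and $\gamma_{x,i}=\sigma_x^i\hat\gamma_x/\sqrt2$.

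Put $\hat B_{x,i}(f)=i\hat\gamma_xB(f_{x,i})$. For fixed $x$ these fields satisfy the same anticommutation relations as the $B(f_{x,i})$. They commute with the spins and with the fields of other sites. They have the same free evolution, and $\omega_0$ restricts to the product of the trace on the spins with their equilibrium states. Finally,
$$i\lambda\gamma_{x,i}B(g_{x,i})=\tfrac\lambda{\sqrt2}\,\sigma_x^i\hat B_{x,i}(g),$$
which is \eqref{spin}. The spin-fermion model is therefore the restriction of \eqref{ham} to an invariant subalgebra, after grouping spins so that the interaction has range one. Its initial states correspond to densities $\varrho$ which are functions of the spins. All our statements restrict to this subalgebra.

\subsection{Return to equilibrium}

Let $\Omega$ and $L$ be the cyclic vector and the Liouvillean in the GNS representation of $\omega_{\mathbb Z}$. The vectors $(Y-\omega_{\mathbb Z}(Y))\Omega$, with $Y$ as in Theorem \ref{main}(b), are dense in $\Omega^\perp$. Their spectral measures have integrable Fourier transforms. So $L$ is absolutely continuous on $\Omega^\perp$, and $e^{itL}\to\kb\Omega\Omega$ weakly. For $X'$ in the commutant and any observable $Y$,
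$$\ip{X'\Omega}{\tau_{\mathbb Z}^t(Y)X'\Omega}=\ip{X'^*X'\Omega}{e^{itL}Y\Omega}\longrightarrow\|X'\Omega\|^2\,\omega_{\mathbb Z}(Y).$$
Since $\omega_{\mathbb Z}$ is a KMS state, the vectors $X'\Omega$ are dense and every normal state is a vector state. Hence every normal state converges to $\omega_{\mathbb Z}$.

\subsection{Preparation of Gibbs states}

Taking $I=\Lambda$ in \eqref{result}, and the supremum over $\|Y\|\le1$, gives \eqref{tmix}.

To compare $\omega_\Lambda$ with the Gibbs state $\omega_H$ of $H$, we use the imaginary-time perturbation series in $\lambda$ \cite[Theorem 5.4.4]{BR}. It expresses $\omega_\Lambda(Y)$, for $Y\in\mathfrak S_\Lambda$, as a ratio $\mathcal Z(Y)/\mathcal Z(1)$, where the term of order zero of $\mathcal Z(Y)$ is $\omega_H(Y)$. Odd orders vanish. At order $2k$ the times range over a simplex of volume $\beta^{2k}/(2k)!$. The factor belonging to $\s$ is at most $\|Y\|$, by H\"older's inequality for the trace. The reservoir factor is a sum over $(2k-1)!!$ pairings. In each pair the labels $j$ coincide, and the two-point function is at most $\|g\|^2$. This order is thus bounded by $\|Y\|(Cn\lambda^2)^k/k!$. Consequently,
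$$|\omega_\Lambda(Y)-\omega_H(Y)|\le Cn\lambda^2\|Y\|\qquad\text{if }n\lambda^2\le c.$$
With $\lambda^2=c\epsilon/n$, this and \eqref{tmix} prove the last claim of Section \ref{appl}.

\appendix
\section{The Araki--Wyss representation}\label{AW}

In self-dual form, the representation \cite{AW} and its companion fields are
$$B(f)=b^*(w_+f)+b(w_+f^\sharp),\qquad\tilde B(f)=b^*(w_-f)-b(w_-f^\sharp).$$
Every $\tilde B(f)$ anticommutes with every $B(f')$, and $\tilde B(f)\Omega_0=\Delta^{1/2}B(f)\Omega_0$. It follows that
\begin{equation}\label{JBJ}
JB(f)B(f')J=-\tilde B(f^\sharp)\tilde B(f'^\sharp),
\end{equation}
since both sides lie in the commutant and agree on $\Omega_0$.

We have $\gamma_j=(c_j^*+c_j)/\sqrt2$ and $\tilde\gamma_j:=\tilde B(e_j)=(c_j^*-c_j)/\sqrt2$. Omitting the index $j$,
$$\sqrt2\,B(e^{-\beta u/4}g)=b^*(g^+)+b(e^{\beta u/2}g^+),\qquad\sqrt2\,\tilde B(e^{\beta u/4}g)=b^*(g^+)-b(e^{-\beta u/2}g^+).$$
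By \eqref{JBJ}, the coupling term of $\sigma(V)-J\sigma(V)J$ is the sum over $j$ of
$$i\lambda\big[\gamma B(e^{-\beta u/4}g)-\tilde\gamma\tilde B(e^{\beta u/4}g)\big]=i\lambda\big[c^*b(g^-)-b^*(g^+)c+c\,b(g^0)\big].$$
This is \eqref{K}.

Let $\vartheta$ be the parity automorphism. The operators $\gamma_j,\tilde\gamma_j$ commute with $\Delta$, and $\tilde\gamma_j\Omega_0=\gamma_j\Omega_0$. Hence
\begin{equation}\label{cj}
c_j\iota(Y)=\tfrac1{\sqrt2}\,\iota\big(\gamma_jY-\vartheta(Y)\gamma_j\big),\qquad c_j^*\iota(Y)=\tfrac1{\sqrt2}\,\iota\big(\gamma_jY+\vartheta(Y)\gamma_j\big).
\end{equation}
As $\|\gamma_j\|=1/\sqrt2$, each right side has the form $\iota(Y')$ with $\|Y'\|\le\|Y\|$.

\end{document}
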